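# Einstein four-manifolds with positive scalar curvature and arbitrarily large second Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge1$ we construct Einstein metrics of positive scalar curvature on $\#m(S^2\times S^2)$ and on $(2m+1)\mathbb{CP}^2\,\#\,m\overline{\mathbb{CP}}{}^2$. Thus infinitely many closed simply connected 4-manifolds carry such metrics, and such metrics can collapse.

## 1 Introduction

### 1.1 The history and the main result

Which closed 4-manifolds carry a metric with $\mathrm{Ric}=3g$? The classical examples are $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$. Page [Pa] found such a metric on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. The Kähler–Einstein problem for del Pezzo surfaces was settled by Tian [Ti], after work of Siu and Tian–Yau. In 2008 Chen, LeBrun and Weber [CLW] treated $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$. As far as we know, $S^4$ and the ten del Pezzo manifolds have remained the only simply connected examples.

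It is a long-standing question whether there are infinitely many, and whether their volumes can tend to zero; see [Be, An] for background. Positive Ricci curvature is no obstruction, by Sha and Yang [ShY]. Infinite families are known in higher dimensions, see for instance [WZ].

More is known in the noncompact Ricci-flat case. Myers [MyR] and Korotkin and Nicolai [KN] found a static periodic chain of black holes, which leads to complete Ricci-flat manifolds of infinite topological type [KRWY]. Li and Sun [LS] used harmonic maps to construct toric gravitational instantons with arbitrarily large second Betti number. These works use Weyl coordinates, which are not available when the Einstein constant is positive. In that case a static pair of black holes was found numerically in [DGSW].

We answer both questions.

**Theorem 1.1.** *For every $m\ge1$, the manifold $\#m(S^2\times S^2)$ carries a smooth $T^2$-invariant metric with $\mathrm{Ric}=3g$.*

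A more precise version is Theorem 2.2. The method also gives non-spin examples of arbitrarily large signature.

**Theorem 1.2.** *For every $m\ge1$, the same holds for $(2m+1)\mathbb{CP}^2\,\#\,m\overline{\mathbb{CP}}{}^2$.*

**Corollary 1.3.**

1. *A closed simply connected smooth spin 4-manifold is homeomorphic to an Einstein manifold of positive scalar curvature if and only if its signature is zero.*
2. *There are closed simply connected 4-manifolds with $\mathrm{Ric}=3g$ and arbitrarily small volume.*
3. *For every $k\ge1$, the complement of $k$ balls in $S^3$ carries a static vacuum metric with positive cosmological constant, whose horizon is the boundary. So does the complement of one ball in any lens space.*

For the classification problem behind (3), see Ambrozio [Am].

Our starting point is Ma's construction of constant mean curvature tori [Ma]. He winds a periodic Delaunay surface around a closed geodesic, with an integer number of periods. He keeps the degenerate part of the equation nonlinear, adds an artificial parameter to it, and controls it by a first integral. The parameter is finally removed by an identity in which it multiplies an integral of fixed sign.

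We follow this plan with the periodic chain of black holes in the role of the Delaunay surface: we close the chain into a ring of $k=m+1$ horizons. The chain serves only as a guide. To reach every $k$, and not only large $k$, we replace perturbation by degree theory. We let $k$ be real, which produces an edge-cone singularity in the sense of [AL]. Cone angles appear as a continuity parameter in [Do], and branched covers give negative Einstein metrics in [FP].

The paper is organized as follows. In Section 2 we reduce the Einstein equation to a surface. In Section 3 we turn it into a fixed point problem. In Section 4 we prove the a priori estimates, Theorem 1.1 and Corollary 1.3. Section 5 proves Theorem 1.2. Appendix A contains two calculations, and Appendix B a lemma on harmonic maps used only in Section 5.

## 2 Geometry of metrics with torus symmetry

### 2.1 The reduced equations

Let $\bar g$ be a metric on a surface, with Gauss curvature $K$, and let $a,b>0$ be functions on it. In this subsection derivatives refer to $\bar g$. Put
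$$g=\bar g+a^2d\theta_1^2+b^2d\theta_2^2,\qquad \rho=ab,\qquad U=\log(a/b).$$
By the warped product formulas, $\mathrm{Ric}=3g$ is equivalent to
$$\Delta\rho=-6\rho,\qquad \operatorname{div}(\rho\nabla U)=0,\tag{2.1}$$
$$b\nabla^2a+a\nabla^2b=(K-3)\rho\,\bar g.\tag{2.2}$$
Equations (2.1) say that $\Delta a/a=\Delta b/b=-3-\langle\nabla\log a,\nabla\log b\rangle$. Given (2.1), the trace of (2.2) is therefore
$$K=-\langle\nabla\log a,\nabla\log b\rangle .\tag{2.3}$$
Hence $\Delta a=(K-3)a$ and $\Delta b=(K-3)b$.

**Lemma 2.1.** *If $\mathrm{Ric}=3g$, then*
$$\Delta K+3\langle\nabla\log\rho,\nabla K\rangle\ge3(K+3)(K-1),\tag{2.4}$$
$$\nabla^2\sqrt\rho\le\tfrac12(K-3)\sqrt\rho\;\bar g.\tag{2.5}$$

*Proof.* There is a trace-free tensor $E$ with
$$\nabla^2a=a\big(\tfrac{K-3}2\bar g+E\big),\qquad \nabla^2b=b\big(\tfrac{K-3}2\bar g-E\big).$$
Bochner's formula for $\langle\nabla a,\nabla b\rangle=-\rho K$ gives
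$$\Delta(-\rho K)=\rho\big((K-3)^2-2|E|^2\big)+\langle\nabla\rho,\nabla K\rangle-(4K-6)\rho K.$$
Since $\Delta\rho=-6\rho$, the left side of (2.4) equals $3(K+3)(K-1)+2|E|^2$. Inequality (2.5) follows from (2.2) and
$$\frac{\nabla^2\sqrt\rho}{\sqrt\rho}=\frac12\Big(\frac{\nabla^2a}a+\frac{\nabla^2b}b\Big)-\frac14\,dU^2.\qquad\square$$

### 2.2 The initial metric and its deformation

Let $(S,\gamma)$ be the unit sphere of $\mathbb R^3$, with coordinates $X_1,X_2,X_3$. From now on derivatives refer to $\gamma$ unless we indicate otherwise. The lune $\Omega=\{X_1,X_2\ge0\}$ is the quotient $S^4/T^2$, and the round metric of $S^4$ is $\gamma+X_1^2d\theta_1^2+X_2^2d\theta_2^2$.

Put $P=(0,0,1)$ and $O=(1,1,0)/\sqrt2$. Let $\mathcal O$ be the set of the four points $(\pm1,\pm1,0)/\sqrt2$. A function on $S$ is *even* if it is even in each $X_i$. It is *symmetric* if it is also invariant under the swap $X_1\leftrightarrow X_2$. For real $k\ge1$ set
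$$\nu_k=\Big(\frac1k-1\Big)\sum_{O'\in\mathcal O}\log|X-O'|.$$
Away from $\mathcal O$ we have $\Delta\nu_k=2-2/k$. We look for metrics of the form
$$\bar g=e^{2\nu}\gamma,\qquad e^{2\nu}=\kappa\, e^{2\nu_k+2\omega},\qquad a=X_1e^\alpha,\qquad b=X_2e^\beta,\tag{2.6}$$
where $\kappa>0$ is a constant. If $\omega$ is continuous, then $\bar g$ has cone angle $2\pi/k$ at the points of $\mathcal O$.

**Theorem 2.2.** *For every real $k\ge1$ there are $\kappa>0$ and continuous even functions $\omega,\alpha,\beta$ such that (2.6) defines a smooth metric with $\mathrm{Ric}=3g$ on $S^4$ minus the torus over $O$. If $k$ is an integer, this metric extends smoothly to the $k$-fold cyclic cover of $S^4$ branched along the torus. That cover is diffeomorphic to $\#(k-1)(S^2\times S^2)$.*

### 2.3 Lifts of even functions

The equations are singular on $\partial\Omega$. We remove the singularity by lifting to spheres of higher dimension. Put
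$$D_iF=\langle\nabla\log|X_i|,\nabla F\rangle,\qquad i=1,2.$$
An even function $F$ lifts to $S^{2j+2}\subset\mathbb R^{j+1}\times\mathbb R^{j+1}\times\mathbb R$ as $F(|x|,|x'|,X_3)$. The volume form becomes a multiple of $|X_1X_2|^jdA_\gamma$, and the Laplacian becomes $\Delta+j(D_1+D_2)$. We use two facts, and their local versions.

**(L1)** $D_iF$ is the Hessian of the lift on a unit vector tangent to the $i$-th spherical fibre. So if the lift is bounded in $W^{2,q}$ for all $q<\infty$, then $D_iF$ is bounded in $L^q(S)$ for all $q<\infty$. The weight is removed by Hölder's inequality.

**(L2)** For $l\ge0$ and $0<\delta<1$, $F$ is $C^{l,\delta}$ if and only if its lift is. Indeed, by the Jackson–Bernstein theorem on spheres, this class consists of the functions uniformly approximable to order $d^{-l-\delta}$ by polynomials of degree $d$. Even polynomials lift to polynomials of the same degree.

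## 3 The reduced system

### 3.1 The sketch of the proof and main difficulties

Given $\omega$, we solve the two equations (2.1) in turn, and then solve (2.3) for a new $\omega$. This defines a compact operator $T_k$. There are three difficulties.

1. Equation (2.3) is a Poisson equation on $S$, and can only be solved up to an artificial constant $c$.
2. The trace-free part of (2.2) is not imposed. Neither is the absence of cone angles along $\partial\Omega$.
3. The conformal factor could concentrate, in particular at the corner $P$.

A first integral removes the first two difficulties (Subsection 3.3). Lemma 2.1 removes the third (Subsection 4.1). The degree of $I-T_k$ can then be computed at the round sphere, where $k=1$.

### 3.2 The operator $T_k$

Fix $k_0>1$ and $p\in(1,2)$ with $p(1-1/k_0)<1$. Then $k\mapsto e^{2\nu_k}$ is continuous from $[1,k_0]$ to $L^p(S)$. Let $\mathcal X$ be the Banach space of continuous symmetric functions on $S$ with mean zero. Take $k\in[1,k_0]$ and $\omega\in\mathcal X$.

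**(a)** Let $\kappa$ and $\rho>0$ be the first eigenvalue and eigenfunction of
$$-\Delta\rho=6\kappa e^{2\nu_k+2\omega}\rho\ \text{ in }\Omega,\qquad\rho=0\ \text{ on }\partial\Omega.$$
Define $\nu$ by (2.6), and write $\rho=X_1X_2h$. We have
$$\int_\Omega|\nabla\rho|^2=\int_\Omega X_1^2X_2^2\big(|\nabla h|^2+6h^2\big),$$
which identifies $H^1_0(\Omega)$ with the invariant functions in $H^1(S^6)$. Hence
$$\Delta_{S^6}h=6(1-e^{2\nu})h.\tag{3.1}$$
By Harnack's inequality $h>0$ everywhere. Normalize $h$ to have mean one on $S^6$, and put $\sigma=\log h$. This function is symmetric.

**(b)** Let $W$ be the unique even solution, odd under the swap, of
$$\operatorname{div}_{S^4}(e^\sigma\nabla W)=-(D_1-D_2)e^\sigma.\tag{3.2}$$
The right side is odd under the swap, so it has integral zero. Put $\alpha=(\sigma+W)/2$ and $\beta=(\sigma-W)/2$. Then $U=\log(X_1/X_2)+W$, and (2.1) holds for $\bar g$.

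**(c)** Put
$$N=1+\langle\nabla\log a,\nabla\log b\rangle=D_2\alpha+D_1\beta+\langle\nabla\alpha,\nabla\beta\rangle,$$
and let $\overline N$ be its mean on $S$. Define $T_k\omega\in\mathcal X$ by
$$\Delta(T_k\omega)=N-\overline N.\tag{3.3}$$

**Lemma 3.1.**

1. *If $e^{2\nu}\le\Lambda e^{2\nu_k}$, then $\|T_k\omega\|_{W^{2,p}}\le C(\Lambda,k_0)$.*
2. *The map $(k,\omega)\mapsto T_k\omega$ is continuous and compact.*
3. *If $T_k\omega=\omega$, then $\omega,\sigma,W$ are smooth on $S\setminus\mathcal O$. If $k=1$, they are smooth on $S$.*

*Proof.* Near $O$ we work in two dimensions, where the potential is bounded in $L^p$. Away from $O$ we work on the lifts, where it is bounded. Harnack's inequality bounds $|\sigma|$. Elliptic estimates then bound $\sigma$ in $W^{2,p}$ near $O$, and its lift to $S^6$ in every $W^{2,q}$ away from $O$. By (L1), the right side of (3.2) is bounded in $L^2$. So $W$ exists and is bounded in $H^1(S^4)$.

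Away from $O$, the lift of $W$ is then bounded in every $W^{2,q}$, and $N$ in every $L^q$. Near $O$, the function $\rho$ is positive and Hölder continuous. So Schauder's estimate for $\operatorname{div}(\rho\nabla U)=0$ bounds $|\nabla U|$. Also $\nabla\sigma$ is bounded in $L^{2p}$ there. Thus $N$ is bounded in $L^p(S)$, which proves (1).

The Rayleigh quotient bounds $\kappa$ on bounded subsets of $\mathcal X$, so (1) gives compactness. Continuity follows from these bounds and the uniqueness in (a), (b), (c).

A fixed point lies in $W^{2,p}\subset C^{0,\delta}$ for some $\delta>0$. Where $\nu_k$ is smooth, (L1), (L2) and Schauder's estimates give
$$\omega\in C^{l,\delta}\Rightarrow\sigma\in C^{l+2,\delta}\Rightarrow W\in C^{l+2,\delta}\Rightarrow N\in C^{l,\delta}\Rightarrow\omega\in C^{l+2,\delta}.$$
This proves (3). $\square$

### 3.3 A first integral

**Proposition 3.2.** *Let $T_k\omega=\omega$. Then (2.2) holds. After $a$ and $b$ are multiplied by a common constant, $g$ is a smooth Einstein metric on $S^4$ minus the torus over $O$. Moreover $|d\rho|_{\bar g}\to0$ at $O$, and if $k>1$ then $K\to0$ at $O$.*

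*Proof.* By (3.3) there is a constant $c$ with $\Delta\nu=N+c$ away from $\mathcal O$. Since $Ke^{2\nu}=1-\Delta\nu$, this reads
$$K+\langle\nabla\log a,\nabla\log b\rangle_{\bar g}=-c\,e^{-2\nu}.\tag{3.4}$$

**Step 1. Cylindrical coordinates.** Choose a stereographic coordinate $\zeta$ with $\zeta(P)=0$, $\zeta(O)=1$ and $\Omega=\{|\arg\zeta|\le\pi/4\}$. Put
$$\zeta^2=\frac{1+e^{iz}}{1-e^{iz}},\qquad z=x+iy,\quad x\in\mathbb R/2\pi\mathbb Z,\quad y\ge0.$$
The corners of $\Omega$ are $z=0,\pi$, and $O$ is at $y=\infty$. A direct calculation gives
$$\gamma=f|dz|^2,\qquad f=\frac1{2|\sin z|\,(\cosh y+|\sin z|)}.$$
Since $|\sin z|^2=\sin^2x+\sinh^2y$, we have $f_y<0$ for $y>0$.

Write $\bar g=e^{2\mu}|dz|^2$. The $dz^2$ component of $b\nabla^2a+a\nabla^2b$, with Hessians taken in $\bar g$, is
$$\Phi=\rho_{zz}-2\mu_z\rho_z-2a_zb_z.$$
Differentiating and using (2.1) and (3.4), we get
$$\Phi_{\bar z}=-\frac c2f\rho_z.\tag{3.5}$$
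The calculation is (A.2) in Appendix A.

**Step 2. Boundary behaviour.** Across $y=0$, one of $a,b$ is odd, while the other and $\mu$ are even. Hence $\operatorname{Re}\Phi=0$ on $y=0$, away from the corners.

The functions $a,b$ are odd under $\zeta\mapsto-\zeta$, so $b\nabla^2a+a\nabla^2b=O(|\zeta|^2)$ at $P$. As $|d\zeta/dz|=O(|\zeta|^{-1})$, the function $\Phi$ is bounded near $P$. By symmetry it is bounded near the other corner.

As $y\to\infty$, the functions $\rho$, $U$ and $\mu+y/k$ converge to constants. Apply elliptic estimates on unit squares to (2.1) and (3.4). They show that the Euclidean gradients of $\rho$ and $U$ tend to zero, that the gradient of $\mu$ is bounded, and then that $\rho_{zz}\to0$. So $\Phi\to0$.

**Step 3. The parameter vanishes.** Our first integral is
$$I(y)=\int_0^{2\pi}\operatorname{Re}\Phi\,dx.$$
It tends to zero as $y\to0$ and as $y\to\infty$. The imaginary part of (3.5) gives $I'=\frac c2\int f\rho_y\,dx$. Therefore
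$$0=c\iint f\rho_y\,dy\,dx=c\iint(-f_y)\rho\,dy\,dx.$$
The last integral is positive, so $c=0$. Now $\Phi$ is bounded and holomorphic, has imaginary boundary values, and tends to zero at infinity. Hence $\Phi=0$. Together with (3.4), this gives (2.2).

**Step 4. Smoothness on $S^4$.** By (2.2), the $\bar g$-Hessian of $a$ vanishes along $\{X_1=0\}$. So $|da|_{\bar g}=e^{\alpha-\nu}$ is constant there. By the swap, $e^{\beta-\nu}$ equals the same constant on $\{X_2=0\}$. Rescale $a$ and $b$ so that this constant is $1$. Then
$$g=e^{2\nu}g_{S^4}+\frac{e^{2\alpha}-e^{2\nu}}{X_1^2}\,(X_1^2d\theta_1)^2+\frac{e^{2\beta}-e^{2\nu}}{X_2^2}\,(X_2^2d\theta_2)^2 .$$
The coefficients are smooth even functions away from $\mathcal O$, and the forms $X_i^2d\theta_i$ are smooth on $S^4$. So $g$ is smooth away from the torus.

**Step 5. The point $O$.** If $k=1$, then $d\rho(O)=0$ by symmetry. Let $k>1$, and let $d$ be the $\gamma$-distance to $O$. From $|\Delta\rho|\le Cd^{2/k-2}$ we get
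$$|\nabla\rho|\le C(1+d^{2/k-1})|\log d|.$$
Also $|\nabla U|\le C$ and $e^{-\nu}\le Cd^{1-1/k}$. So $|d\rho|_{\bar g}$ and $|dU|_{\bar g}$ tend to zero, and by (2.3) so does $K$. $\square$

## 4 The existence of Einstein metrics

### 4.1 A priori estimates

In this subsection $\omega$ is a fixed point of $T_k$, with $1\le k\le k_0$.

**Lemma 4.1.** *We have $K\le1$.*

*Proof.* The function $K$ is even and smooth away from $\mathcal O$. At $\mathcal O$ it is smooth if $k=1$, and tends to zero if $k>1$. So if $\sup K>1$, the supremum is attained at a smooth point. There $\nabla K=0$ and $\Delta K\le0$. Also $D_iK\le0$ by (L1), even if the point lies on $\partial\Omega$. Since
$$\langle\nabla\log\rho,\nabla K\rangle=(D_1+D_2)K+\langle\nabla\sigma,\nabla K\rangle,$$
this contradicts (2.4), which extends to $\partial\Omega$ by continuity. $\square$

**Lemma 4.2.** *Let $r$ be the $\bar g$-distance from $P$. On the hemisphere $H=\{X_3>0\}$ the function $\cos r$ is smooth and positive, and $\Delta_{\bar g}\cos r\le-2\cos r$.*

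*Proof.* Lengths and geodesics refer to $\bar g$. We use Sturm's comparison in the following form. If $F>0$ and $F''+F\le0$ on $(0,\ell]$, then $\ell<\pi$. If also $F'(\ell)=0$, then $\ell\le\pi/2$. By (2.5) and Lemma 4.1, this applies to $F=\sqrt\rho$ along geodesics in the interior of $\Omega$.

**Step 1. Length bounds.** The fixed curves of the reflections are geodesics away from $\mathcal O$. The diagonal $\{X_1=X_2\}$ from $P$ to $O$ has length at most $\pi/2$, because $|d\rho|_{\bar g}\to0$ at $O$.

On the side $\{X_2=0\}$, equation (2.3) shows that the second normal derivative of $a$ is $-Ka$. Along this side, therefore,
$$a''=(2K-3)a\le-a.$$
Since $a'=0$ at the equator $\partial H$, the arc from $P$ to the equator has length at most $\pi/2$. The same holds for $\{X_1=0\}$.

A shortest path cannot pass through a cone point of angle less than $2\pi$. The foldings $X_i\mapsto|X_i|$ preserve length, so they take shortest paths from $P$ to shortest paths, which have no corners. It follows that a shortest path from $P$ to $x\in\overline H\setminus\mathcal O$ stays in $H$ before reaching $x$. If $x$ is interior to $\Omega$, the path also stays in the interior of $\Omega$ after leaving $P$. Hence $r(x)<\pi$ for all $x\in\overline H\setminus\mathcal O$. As $K\le1$, none of these paths contains a point conjugate to $P$.

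**Step 2. Shortest paths are unique.** We use the classical argument of Poincaré and Myers [MyS]. Suppose two shortest paths join $P$ to $x\in\overline H\setminus\mathcal O$. They bound a closed disc $D\subset H\cup\{x\}$. Distinct shortest paths from $P$ can meet again only at a common endpoint. So a geodesic entering $D$ at $P$ stays in $D$ as long as it minimizes.

Consider the pairs of distinct directions pointing into $D$ whose geodesics minimize up to a common endpoint. As there are no conjugate points, these pairs form a compact set. Choose one enclosing the least angle, and replace $D$ and $x$ accordingly.

A geodesic with an intermediate direction has a cut point $x'\in D$. Either $x'=x$, or $x'$ is interior to $D$. In the second case, $x'$ is not conjugate to $P$, so it is the end of a second shortest path, which lies in $D$. Both cases give a pair with a smaller angle, a contradiction.

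**Step 3. Conclusion.** By Step 2, $r$ is smooth on $H\setminus\{P\}$ and has no critical point there. Let $x\in\partial H$ be a maximum point of $r$ on $\overline H$. If $x\in\mathcal O$, or if $X_1X_2=0$ at $x$, then $r(x)\le\pi/2$ by Step 1.

Otherwise, by the first variation formula, the unique shortest path to $x$ is orthogonal to the equator. Since $\rho$ is even in $X_3$, the derivative of $\sqrt{|\rho|}$ along this path vanishes at $x$. Again $r(x)\le\pi/2$.

Thus $r<\pi/2$ on $H$. The Hessian comparison theorem for $K\le1$ gives $\Delta_{\bar g}r\ge\cot r$, and the lemma follows. $\square$

**Lemma 4.3.** *Let $i\in\{1,2,3\}$, and let $\eta$ be a Lipschitz function on $S$ vanishing on $\{X_i=0\}$. Then*
$$2\int_S\eta^2\,dA_{\bar g}\le\int_S|\nabla\eta|^2\,dA_\gamma.\tag{4.1}$$
*Consequently $\operatorname{Area}_{\bar g}(S)\le4\pi$, and every $\gamma$-disc of small radius $\delta$ has $\bar g$-area at most $C/|\log\delta|$.*

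*Proof.* On $\{X_i>0\}$ there is a positive function $F$ with $\Delta_{\bar g}F\le-2F$: take $a$, $b$ and $\cos r$ for $i=1,2,3$. The inequality holds weakly across $\mathcal O$, because $F$ is bounded and points have zero capacity. Testing it with $\eta^2/F$ gives (4.1) for $\eta$ compactly supported in this hemisphere. The general case follows by approximation and reflection.

As in Hersch's argument [He], take $\eta=X_i$ and sum over $i$. This gives $2\operatorname{Area}_{\bar g}(S)\le8\pi$. Finally, each point of $S$ has $|X_i|\ge1/\sqrt3$ for some $i$. Apply (4.1) to a logarithmic cutoff centred at that point. $\square$

**Proposition 4.4.** *The fixed points of $T_k$, $1\le k\le k_0$, form a bounded subset of $\mathcal X$. The only fixed point of $T_1$ is $0$.*

*Proof.* We have $-\Delta\omega=Ke^{2\nu}+1-2/k$. Green's formula and $K\le1$ give
$$\omega(X)\le C+\frac1{2\pi}\int_S\log\frac2{|X-Y|}\,dA_{\bar g}(Y).\tag{4.2}$$
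We argue as Brezis and Merle [BM]. Given $q<\infty$, use Lemma 4.3 to choose $\delta$ such that discs of radius $2\delta$ have $\bar g$-area at most $2\pi/q$. Let $X$ range over a disc of radius $\delta$. The part of the integral outside the doubled disc is bounded. Applying Jensen's inequality to the rest, we bound $e^{q\omega(X)}$ by an average over $Y$ of the functions $C|X-Y|^{-1}$. So $e^\omega$ is bounded in every $L^q$.

The area bound and Jensen's inequality also bound $\kappa$ from above. Hence $e^{2\nu}$ is bounded in $L^{p'}$ for $1<p'<p$. Now (4.2) gives $\omega\le C$. Thus $e^{2\nu}\le Ce^{2\nu_k}$, and Lemma 3.1(1) bounds $\omega=T_k\omega$.

For $k=1$, the Gauss–Bonnet theorem gives
$$4\pi=\int_SK\,dA_{\bar g}\le\operatorname{Area}_{\bar g}(S)\le4\pi.$$
So $K\equiv1$, and $\bar g$ is a Möbius pull-back of $\gamma$. As $\nu$ is even, $\nu=0$ and $\omega=0$. Conversely, $\omega=0$ gives $\kappa=1$ and $\sigma=W=N=0$, so $T_10=0$. $\square$

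### 4.2 A fixed point argument

**Proposition 4.5.** *For every $k\ge1$, the Leray–Schauder degree of $I-T_k$ on large balls of $\mathcal X$ is $\pm1$. In particular $T_k$ has a fixed point.*

*Proof.* By Lemma 3.1, Proposition 4.4 and homotopy invariance, the degree equals the index of $0$ as a fixed point of $T_1$. The eigenvalue in (a) is simple. So the implicit function theorem, in the spaces $W^{2,q}$ on the lifts, shows that $T_1$ is differentiable at $0$. Its derivative $L$ is compact, and it suffices to prove that $I-L$ is invertible.

Linearizing (3.1), (3.2) and (3.3), we obtain, up to additive constants,
$$\Delta_{S^6}\dot\sigma=-12\dot\omega,\qquad\Delta_{S^4}\dot W=-(D_1-D_2)\dot\sigma,$$
$$\Delta(L\dot\omega)=\tfrac12(D_1+D_2)\dot\sigma-\tfrac12(D_1-D_2)\dot W.$$
Since $D_iX_j^2=2\delta_{ij}-2X_j^2$, all these operators preserve the polynomials of degree at most $d$ in $(X_1^2,X_2^2)$. Modulo lower degree, each $D_i$ acts as $-2d$, while $\Delta$ acts as $-2d(2d+1)$ and $\Delta_{S^6}$ as $-2d(2d+5)$.

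So $L$ preserves the symmetric polynomials of mean zero and degree at most $d$. Modulo lower degree it acts as multiplication by
$$\frac6{d(2d+1)(2d+5)}\le\frac27\qquad(d\ge1).$$
Hence the range of $I-L$ contains all these polynomials, which are dense in $\mathcal X$. Being Fredholm of index zero, $I-L$ is invertible. $\square$

### 4.3 The branched cover and the last step of the proof

*Proof of Theorems 2.2 and 1.1.* The first assertion of Theorem 2.2 follows from Propositions 4.5 and 3.2.

Let $k$ be an integer, and pull the solution back to the disc with coordinate $\xi=e^{iz/k}$. There $\bar g=e^{2\tilde\mu}|d\xi|^2$, where $\tilde\mu=\mu+y/k+\log k$. The functions $\tilde\mu,\rho,U$ are continuous at $\xi=0$, and $\rho(0)>0$. On the punctured disc they satisfy the Euclidean equations
$$\Delta\rho=-6e^{2\tilde\mu}\rho,\qquad\operatorname{div}(\rho\nabla U)=0,\qquad4\Delta\tilde\mu=|\nabla\log\rho|^2-|\nabla U|^2.$$
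Take these in order. Each time the isolated singularity is removable, because the solution is bounded, and the solution lies in every $W^{2,q}$. By iteration all three functions are smooth. So $g$ is a smooth Einstein metric on the branched cover $M_k$.

The orbit space of $M_k$ is a $2k$-gon. The circles $\theta_1$ and $\theta_2$ collapse alternately over its sides. Thus $M_1=S^4$ and $M_2=S^2\times S^2$. For $k\ge3$, an arc joining the first side to the fourth has preimage $S^3$, with the standard torus action. Cutting along it gives $M_k=M_2\#M_{k-1}$, as in [OR]. So $M_k=\#(k-1)(S^2\times S^2)$. $\square$

*Proof of Corollary 1.3.* (1) By Lichnerowicz's theorem, a spin 4-manifold of positive scalar curvature has signature zero. Conversely, by Freedman [Fr], a closed simply connected smooth spin 4-manifold of signature zero is homeomorphic to some $M_k$.

(2) By Myers' theorem, $M_k$ has diameter at most $\pi$. Closed 4-manifolds with $|\mathrm{Ric}|\le3$, bounded diameter and volume bounded below have finitely many diffeomorphism types [CN]. So $\operatorname{Vol}(M_k)\to0$.

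(3) The slice $\{\theta_1=0\}$ of $M_k$ is $S^3$ minus $k$ balls placed along a circle. Its metric $g_3=\bar g+b^2d\theta_2^2$ satisfies the static equations
$$\nabla^2a=a(\mathrm{Ric}_{g_3}-3g_3),\qquad\Delta_{g_3}a=-3a,$$
and $a$ vanishes exactly on the boundary. If $\gcd(k,l)=1$, the isometry $(\xi,\theta_2)\mapsto(e^{2\pi i/k}\xi,\theta_2+2\pi l/k)$ generates a free action that preserves $a$. The quotient is $L(k,l)$ minus a ball. $\square$

## 5 The non-spin manifolds

### 5.1 Non-diagonal metrics

Let $\mathbb H$ be the upper half-plane with curvature $-1$. For a map $\Psi=w+ie^V$ into $\mathbb H$, consider
$$g=\bar g+\rho e^{-V}|d\theta_2+\Psi\,d\theta_1|^2.$$
Linear changes of $(\theta_1,\theta_2)$ with determinant $\pm1$ act on $\Psi$ by isometries. Put $s=\log\rho$. The standard reduction of $\mathrm{Ric}=3g$, with derivatives in $\bar g$, is
$$\Delta\rho=-6\rho,\qquad\operatorname{div}(\rho\,d\Psi)=0,\tag{5.1}$$
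$$\nabla^2s+\tfrac12ds^2+\tfrac12\Psi^*g_{\mathbb H}=(K-3)\bar g.\tag{5.2}$$
The second equation in (5.1) is the weighted harmonic map equation
$$\operatorname{div}(\rho e^{-2V}\nabla w)=0,\qquad\operatorname{div}(\rho\nabla V)=-\rho e^{-2V}|\nabla w|^2.\tag{5.3}$$
The trace of (5.2) is $4K=|d\Psi|^2-|ds|^2$. The metrics of Section 2 correspond to $\Psi=ie^U$.

We also use the Fermi coordinates $U=\log|\Psi|$ and $\sinh\tau=we^{-V}$, in which $g_{\mathbb H}=d\tau^2+\cosh^2\tau\,dU^2$. With $a^2=\rho e^U$ and $b^2=\rho e^{-U}$ as before,
$$g=\bar g+\cosh\tau\,(a^2d\theta_1^2+b^2d\theta_2^2)+2\rho\sinh\tau\,d\theta_1d\theta_2.\tag{5.4}$$

Let $Q\subset S$ be the triangle $\{0\le X_2\le X_1,\ X_3\ge0\}$. Its sides are $\Sigma_0\subset\{X_2=0\}$, $\Sigma_1\subset\{X_1=X_2\}$ and $\Sigma_2\subset\{X_3=0\}$. For $\vartheta\in[\pi/3,\pi/2]$, the geodesics
$$\ell_1=\{|\Psi|=1\},\qquad\ell_2=\{w=\cos\vartheta\}$$
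meet at $e^{i\vartheta}$ with angle $\vartheta$. Call a map $\Psi:Q\setminus\Sigma_0\to\mathbb H$ *admissible* if it sends $\Sigma_j$ into $\ell_j$ for $j=1,2$. We continue it across $\Sigma_j$ by reflection in $\ell_j$.

**Lemma 5.1.** *Fix $k\ge3$. Let $\omega\in\mathcal X$, and let $\rho$ be given by (a) in Subsection 3.2. There is a unique admissible $\Psi$ that stays at bounded distance from $iX_1/X_2$, tends to $e^{i\vartheta}$ at $O$, and whose continuation solves (5.3). In the coordinate $z$ it satisfies $|d\Psi|=O(e^{-y/2})$ as $y\to\infty$.*

*Define $T_{k,\vartheta}\,\omega$ by (3.3), with $N=1+\frac14(|ds|_\gamma^2-|d\Psi|_\gamma^2)$ extended symmetrically to $S$. Then:*

1. *If $e^{2\nu}\le\Lambda e^{2\nu_k}$, then $\|T_{k,\vartheta}\,\omega\|_{W^{2,p}}\le C$, where $p>1$ and $C$ depend only on $\Lambda$ and $k$.*
2. *The map $(\vartheta,\omega)\mapsto T_{k,\vartheta}\,\omega$ is continuous and compact.*
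3. *At a fixed point, $\omega$ and $\sigma$ are smooth away from $\mathcal O$. The functions $W=U-\log(X_1/X_2)$ and $t=\tau/(X_1X_2)$ extend near $\Sigma_0$ as smooth functions, even in $X_1$ and $X_2$.*

We prove this lemma in Appendix B. By uniqueness, $T_{k,\pi/2}=T_k$.

### 5.2 The proof of Theorem 1.2

Put $j=m+1$ and $k=3j/2\ge3$.

**Step 1. Fixed points are Einstein.** Let $\Phi$ be $\rho$ times the $dz^2$ component of the left side of (5.2). By (A.2), it satisfies (3.5). It differs from the expression in Subsection 3.3 by
$$\tfrac12\rho\,(\tau_z^2+\sinh^2\tau\,U_z^2).$$
By Lemma 5.1 this term is bounded, vanishes on $y=0$, and tends to zero as $y\to\infty$. So the proof of Proposition 3.2 gives $c=0$ and $\Phi=0$, and (5.2) holds.

Multiplying (5.2) by $\rho$ shows again that the Hessian of $b$ vanishes on $\Sigma_0$. Normalize $\rho$ so that $|db|_{\bar g}=1$ there. Both $\cosh\tau-1$ and $\rho\sinh\tau$ are $X_1^2X_2^2$ times smooth even functions. Hence (5.4) is smooth over $\Sigma_0$, including the corner. Since $1/k<1/2$, both $|d\Psi|_{\bar g}$ and $|d\rho|_{\bar g}$ tend to zero at $O$.

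**Step 2. Fixed points are bounded.** Let $J$ be the Jacobian of $\Psi$ with respect to $\bar g$, and put $K_\pm=K\pm J/2$. By Appendix A, each of $K_\pm$ satisfies (2.4).

The reflections in $\Sigma_1,\Sigma_2$ preserve $J$, because they reverse the orientations of both domain and target. The formula $J\,dA_{\bar g}=\pm\cosh\tau\,d\tau\wedge dU$ and Lemma 5.1(3) show that $J$ extends from $\Omega$ to a smooth even function away from $\mathcal O$. Also $K_\pm\to0$ at $O$. The proof of Lemma 4.1 now gives $K_\pm\le1$, so $K\le1$.

Inequality (2.5) follows from (5.2). The function $\tilde a=(\rho e^V)^{1/2}$ is smooth and positive near $\Sigma_0\setminus\{P\}$, and is even across $\Sigma_0$ and $\Sigma_2$. With derivatives in $\bar g$, (5.1) and the trace of (5.2) give
$$K=-\langle\nabla\log\tilde a,\nabla\log(\rho/\tilde a)\rangle+\tfrac14e^{-2V}|\nabla w|^2,$$
$$\Delta\tilde a=\big(K-3-\tfrac34e^{-2V}|\nabla w|^2\big)\tilde a\le-2\tilde a.$$
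In particular $\tilde a''=(2K-3)\tilde a$ along $\Sigma_0$. So Lemma 4.2 holds, with $\tilde a$ in place of $a$ in its proof.

Up to symmetry, each point of $S$ now has a neighbourhood of fixed size on which one of $\cos r$, $\rho$, $\tilde a$ is a positive supersolution of $\Delta_{\bar g}+2$. As in Lemma 4.3, discs of radius $\delta$ have $\bar g$-area at most $C/|\log\delta|$. In particular the total area is bounded. The proof of Proposition 4.4 then bounds the fixed points, uniformly in $\vartheta$.

**Step 3. The manifold.** By homotopy invariance and Proposition 4.5, $T_{k,\pi/3}$ has a fixed point. For its metric, $Q$ has angle $\pi/(3j)$ at $O$. So $6j$ reflected copies of $Q$ form a polygon with $3j$ sides. The reflections in $\ell_1$ and $\ell_2$ generate a dihedral group of order six, so $\Psi$ continues to a single-valued map on this polygon.

At the centre, $\Psi$ is continuous and has bounded gradient. The argument of Subsection 4.3, applied to (5.3), shows that the solution is smooth there.

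The two reflections are induced by
$$(\theta_1,\theta_2)\mapsto(\theta_2,\theta_1),\qquad(\theta_1,\theta_2)\mapsto(-\theta_1,\theta_1+\theta_2).$$
Both lie in $GL_2(\mathbb Z)$. So by Step 1 the metric closes smoothly over every side and corner. The circles collapsing over successive sides are $(0,1),(1,0),(1,-1)$, repeated $j$ times. Thus our Einstein manifold is the $j$-fold cyclic cover of $\mathbb{CP}^2$ branched along a principal orbit.

By Orlik and Raymond [OR], this manifold is simply connected and is a connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$. An arc from the first side to the third splits off a projective plane. Since $\mathbb{CP}^2\#(S^2\times S^2)\cong2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, the manifold is a sum of projective planes alone.

Its Euler characteristic is $3j$, the number of fixed points. Its signature is $j$ by Hirzebruch's formula for branched covers [Hi], since the branch torus has self-intersection zero. So it is $(2j-1)\mathbb{CP}^2\#(j-1)\overline{\mathbb{CP}}{}^2$. $\square$

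## Appendix A. The calculation of two identities

Write $\bar g=e^{2\mu}|dz|^2$, and put
$$A=e^{-V}\partial_z\Psi,\qquad B=e^{-V}\partial_z\bar\Psi,$$
$$K_+=e^{-2\mu}(|A|^2-|s_z|^2),\qquad K_-=e^{-2\mu}(|B|^2-|s_z|^2).$$
In the diagonal case $A=-B=iU_z$, and $K_\pm=-\langle\nabla\log a,\nabla\log b\rangle_{\bar g}$. Let $\nabla$ be the connection induced by $\bar g$ and $\mathbb H$. Equations (5.1) read
$$s_{z\bar z}=-|s_z|^2-\tfrac32e^{2\mu},\qquad\nabla_{\bar z}A=\nabla_z\bar B=-\tfrac12(s_{\bar z}A+s_z\bar B).\tag{A.1}$$

**The derivative of $\Phi$.** We have $\Phi=\rho_{zz}-2\mu_z\rho_z-\frac12\rho s_z^2+\frac12\rho AB$. By (A.1),
$$(\rho_{zz}-2\mu_z\rho_z)_{\bar z}=-\big(\tfrac32e^{2\mu}+2\mu_{z\bar z}\big)\rho_z,$$
$$(-\tfrac12\rho s_z^2)_{\bar z}=\big(\tfrac12|s_z|^2+\tfrac32e^{2\mu}\big)\rho_z,\qquad(\tfrac12\rho AB)_{\bar z}=-\tfrac14(|A|^2+|B|^2)\rho_z.$$
Since $-4\mu_{z\bar z}=Ke^{2\mu}$, the sum is
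$$\Phi_{\bar z}=\tfrac12e^{2\mu}\rho_z\Big(K-\frac{K_++K_-}2\Big).\tag{A.2}$$

**The equation for $K_\pm$.** Assume also (5.2). Then $K_\pm=K\pm J/2$ and $\nabla_zs_z=-\frac12(s_z^2+AB)$. Put $F=\nabla_zA+s_zA$. Differentiating $K_+$ gives
$$(K_+)_z=e^{-2\mu}F\bar A+\tfrac32(1-K_+)s_z.\tag{A.3}$$
The Ricci identity is $[\nabla_{\bar z},\nabla_z]A=\frac12e^{2\mu}(K+K_+-K_-)A$. With (A.1) it gives
$$\nabla_{\bar z}F+\tfrac12s_{\bar z}F=e^{2\mu}\Big(\frac{K_--3}4+\frac{K+K_+-K_-}2\Big)A=\tfrac34e^{2\mu}(K_+-1)A.$$
Now differentiate (A.3) in $\bar z$, and use (A.3) again to eliminate $F\bar A$. The result is
$$\Delta_{\bar g}K_++3\langle ds,dK_+\rangle_{\bar g}=3(K_++3)(K_+-1)+4e^{-4\mu}|F|^2.$$
Reversing the orientation of $\mathbb H$ gives the corresponding identity for $K_-$.

## Appendix B. The proof of Lemma 5.1

We follow the exhaustion method of Weinstein [We]. Constants depend only on $\Lambda$ and $k$, through the bounds on $\sigma$ in the proof of Lemma 3.1.

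We use two standard facts about maps into $\mathbb H$.

- Let $d$ be the distance between two maps. The energy density $e$ along the geodesic homotopy between them satisfies $e''\ge2|\nabla d|^2$. Also $\rho^{-1}\operatorname{div}(\rho\nabla d)$ is at least minus the sum of the norms of their weighted tension fields [ScY].
- Harmonic maps with image in a ball of fixed radius satisfy interior gradient estimates [GH].

**Step 1. Existence.** Choose an admissible map $\Psi_0$, smooth after reflection and depending smoothly on $\vartheta$, as follows. Near $O$ it equals $e^{i\vartheta}$. Near $\Sigma_0$ it equals $w_0+iX_1/X_2$, where $w_0\in[0,\cos\vartheta]$ is smooth and even, vanishes near $P$, and equals $\cos\vartheta$ near $\Sigma_2$. By (5.3), its weighted tension $\mathfrak t$ is $O(1+|D_1\sigma|+|D_2\sigma|)$, and it vanishes near $O$. So $\mathfrak t$ is bounded in every $L^q$.

On $Q\cap\{X_1X_2\ge\epsilon\}$, minimize $\int\rho|d\Psi|^2$ among admissible maps equal to $\Psi_0$ on $\{X_1X_2=\epsilon\}$. The nearest point projection onto the convex set $\{0\le w\le\cos\vartheta,\ |\Psi|\ge1\}$ maps each $\ell_j$ into itself, because $\vartheta\le\pi/2$. So we may take the minimizer to have values in this set.

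Put $d=\operatorname{dist}(\Psi,\Psi_0)$, extended by zero and by symmetry, and lifted to $S^4$. Let $B_O$ be a fixed neighbourhood of $O$ on which $\Psi_0$ is constant. Along the geodesic homotopy from $\Psi_0$ to $\Psi$, the quantity $e(1)-e(0)-e'(0)$ is at least $|\nabla d|^2$ everywhere. On $B_O$ it equals $|d\Psi|^2$. By minimality and integration by parts,
$$\int\rho|\nabla d|^2+\int_{B_O}\rho|d\Psi|^2\le4\int\rho\,|\mathfrak t|\,d.\tag{B.1}$$

In the coordinate $z$, the triangle $Q$ is a half-strip of width $\pi/2$. Each cross-section is mapped to a curve from $\ell_1$ to $\ell_2$. Apply the inverse exponential map at $e^{i\vartheta}$, which is 1-Lipschitz, and then Wirtinger's inequality. This gives, in $B_O$,
$$\int|\Psi_x|^2dx\ge(2\vartheta/\pi)^2\int d^2\,dx.\tag{B.2}$$
Now (B.1), (B.2) and Poincaré's inequality bound $d$ in $H^1(S^4)$. Since $\operatorname{div}(\rho\nabla d)\ge-\rho|\mathfrak t|$, Moser's estimate bounds $\sup d$. Letting $\epsilon\to0$, we obtain a solution $\Psi$ with $d\le C$, with $0\le w\le\frac12$ on $Q$, and with bounded energy on $B_O$.

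**Step 2. The point $O$, and uniqueness.** Let $\mathcal E(y)$ be the energy above height $y$. For large $y$ we have $\operatorname{div}(\rho\nabla d^2)\ge2\rho|d\Psi|^2$. Also $\rho$ tends to a positive constant. With (B.2) this gives
$$\mathcal E(y)\le\int\rho\,d\,|d_y|\,dx\le-\Big(\frac\pi{4\vartheta}+o(1)\Big)\mathcal E'(y).$$
As $4\vartheta/\pi\ge4/3$, we get $\mathcal E\le Ce^{-y}$. Interior estimates then give $d+|d\Psi|\le Ce^{-y/2}$. In particular $N$ is bounded in $L^p$ near $O$.

The distance between two solutions as in the lemma is a bounded subsolution on $S^4$ minus a set of zero capacity. So it is constant. It tends to zero at $O$, which proves uniqueness.

**Step 3. The side $\Sigma_0$.** Take a point of $\Sigma_0$ at $\gamma$-distance $r$ from $P$. Dilate the disc of radius $r/4$ around it to unit size, and let $\varrho$ be the dilated distance to $\Sigma_0$. The function $\tilde V=V-\log(X_1/X_2)$ is bounded.

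Interior estimates give $|\nabla V|\le C/\varrho$. The first equation of (5.3) then gives $|\nabla w|\le C/\varrho$, so $e^{-2V}|\nabla w|^2$ is bounded. By the second equation, the lift of $\tilde V$ to $\mathbb R^2\times\mathbb R$ is bounded in every $W^{2,q}$. The axis is removable here because $\tilde V$ is bounded.

The first equation has weight $\varrho^3$ times a positive $C^1$ function. It is therefore uniformly elliptic on $\mathbb R^4\times\mathbb R$. So $w\ge0$ satisfies Harnack's inequality and $W^{2,q}$ estimates there. All these bounds are uniform in $r$.

**Step 4. The corner.** In Fermi coordinates the equations are
$$\operatorname{div}(\rho\nabla\tau)=\rho\sinh\tau\cosh\tau\,|\nabla U|^2,\tag{B.3}$$
$$\operatorname{div}_{S^4}(e^\sigma\cosh^2\tau\,\nabla W)=-(D_1-D_2)(e^\sigma\cosh^2\tau).\tag{B.4}$$
The function $\tau\ge0$ is bounded and invariant under the swap. Let $M(r)$ be its supremum within distance $r$ of $P$. Step 3 and interior estimates for (B.3) show that, at distance between $r/2$ and $r$ from $P$,
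$$\tau\le CM(2r)\frac{X_1X_2}{r^2},\qquad|\nabla\tau|\le\frac{CM(2r)}r.\tag{B.5}$$
So the lift of $\tau$ to $S^4$ is a subsolution which is at most $M(2r)/2$ on a fixed fraction of the ball of radius $r$. The weak Harnack inequality gives $M(r)\le(1-c_0)M(2r)$ with $c_0>0$. Hence $M(r)\le Cr^\delta$ for some $\delta>0$.

The right side of (B.4) is now $O(|D_1\sigma|+|D_2\sigma|+r^{2\delta-2})$, which lies in $L^{q_0}(S^4)$ for some $q_0>2$. So $W$ is Hölder continuous at $P$. Decrease $\delta$ and apply rescaled $W^{2,q}$ estimates on dyadic annuli. The $L^q$ means of $D_iW$, $|\nabla W|^2$ and $N$ on these annuli are then $O(r^{\delta-2})$.

Thus $N$ is bounded in $L^p(S)$ for some $p>1$, which proves (1). Assertion (2) follows from (1) and uniqueness, as in Lemma 3.1.

**Step 5. Smoothness at a fixed point.** Put $G(\tau)=\sinh(2\tau)/(2\tau)$. In terms of $t=\tau/(X_1X_2)$, equation (B.3) becomes
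$$\operatorname{div}_{S^8}(e^\sigma\nabla t)=e^\sigma R\,t,\tag{B.6}$$
where
$$R=10-(D_1+D_2)\sigma+G(\tau)\big(2(D_1-D_2)W+|\nabla W|^2\big)+\frac{G(\tau)-1}{\tau^2}(X_1^2+X_2^2)\,t^2.$$
By Step 4, $R\in L^{q_1}(S^8)$ near $P$ for some $q_1>4$. By Steps 3 and 4, $|t|+r|\nabla t|\le Cr^{\delta-2}$. So $t$ is an $H^1$ weak solution across $P$, and is therefore bounded.

Then $M(r)\le Cr^2$. By (B.5) and (B.4), the lift of $W$ lies in every $W^{2,q}$. By (L1) and (B.6), so does the lift of $t$. In particular $t\in C^{1,\delta}$.

The terms $D_i(\cosh^2\tau)$ are smooth expressions in $t$ and $\nabla t$. So if $\omega\in C^{l,\delta}$ and $t\in C^{l+1,\delta}$ near $\Sigma_0$, then (3.1), (B.4), (B.6) and (3.3) give in turn $\sigma,W,t,\omega\in C^{l+2,\delta}$. Away from $\Sigma_0$ and $O$, the same iteration applies directly to (5.3). This proves (3). $\square$
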